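\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{corollaryc}{Corollary C}
\newtheorem*{theoremd}{Theorem D}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition*}{Definition}
\let\leq=\leqslant
\let\geq=\geqslant
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Ex}{\mathbf{E}\,}
\newcommand{\Aut}{\operatorname{Aut}}
\numberwithin{equation}{section}

\begin{document}

\title[Centralizers of bounded rank]{Nilpotent groups of automorphisms\\ with centralizers of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a nontrivial finite nilpotent group acting on a finite group $G$, and let $\alpha$ be the number of prime factors of $|A|$ counted with multiplicities. Suppose that $C_G(A)$ has (Pr\"ufer) rank $r$. We prove that if $G$ is soluble, then it has a characteristic subgroup of $(|A|,r)$-bounded index whose Fitting height is $O(\alpha\log 2\alpha)$. No coprimeness is assumed. The conclusion fails for every non-nilpotent $A$, and the bound for the Fitting height is optimal up to a logarithmic factor. For arbitrary $G$ the same holds for the generalized Fitting height, and $G$ has boundedly many non-abelian composition factors, each of bounded order or of bounded Lie rank. Both results also hold for any group $A$, soluble or not, of order coprime to $|G|$. The main tool is a classification-free theorem on arbitrary actions: if $A$ acts on a soluble group of large Fitting height, then there is a non-central chief factor, of characteristic $p$ say, in which the fixed points of every $p'$-subgroup of $A$ account for a definite proportion of the dimension.
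\end{abstract}

\maketitle

\section{Introduction}

A finite group has (Pr\"ufer) rank at most $r$ if all its subgroups are $r$-generated. When a group $A$ acts on a finite group $G$, a condition on the rank can be imposed on either of two dual objects: the set $I_G(A)$ of commutators $[g,a]$, or the fixed-point subgroup $C_G(A)$. On the side of commutators, C.~Acciarri, R.~Guralnick, E.~Khukhro, and P.~Shumyatsky obtained results that need no coprimeness. If all subgroups generated by subsets of $I_G(A)$ are $r$-generated, then the rank of $[G,A]$ is bounded in terms of $r$ when $G$ is soluble \cite{agks1}. When $A$ is a Carter subgroup of an arbitrary finite group, the only obstructions are certain composition factors $PSL_2(q)$ \cite{agks2}.

In this paper we remove coprimeness on the side of fixed points, where the questions are much older. Here the expected conclusion is that $G$ is almost of small Fitting height. We write $h(G)$ for the Fitting height, $F_i(G)$ for the terms of the Fitting series, and $\alpha(A)$ for the number of prime factors of $|A|$ counted with multiplicities. Logarithms are to base~$2$. A quantity is ``$(a,b,\dots)$-bounded'' if it has an upper bound depending only on $a,b,\dots$.

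\begin{theorema}
There is an absolute constant $c$ with the following property. Let a finite group $A\ne 1$ act on a finite soluble group $G$, and put $\alpha=\alpha(A)$. Suppose that $A$ is nilpotent or $(|A|,|G|)=1$, and that $C_G(A)$ has rank at most $r$. Then the index $|G:F_m(G)|$ is $(|A|,r)$-bounded for some $m\leq c\,\alpha\log 2\alpha$.
\end{theorema}

As explained in \S\,\ref{s-ex}, the nilpotent groups are exactly the groups $A$ for which such a result holds without coprimeness, and $m$ cannot be taken smaller than $\alpha$.

Theorem~A brings together three lines of earlier work; see \cite{khu13} for a survey. The first concerns coprime actions of soluble groups $A$. J.~G.~Thompson \cite{tho} bounded $h(G)$ in terms of $\alpha$ and $h(C_G(A))$, and A.~Turull \cite{tur} made the bound linear. B.~Hartley and I.~M.~Isaacs \cite{HI} then bounded $|G:F_{2\alpha+1}(G)|$ in terms of $|A|$ and the order of $C_G(A)$.

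The second line concerns non-coprime actions of nilpotent groups. E.~C.~Dade's theorem on Carter subgroups \cite{dade} gives a bound for $h(G)$, exponential in $\alpha$, when $C_G(A)=1$. Better bounds in special cases are in \cite{jab,GE}. The extension of Dade's theorem to centralizers of bounded order is a problem going back to V.~V.~Belyaev and B.~Hartley. It was settled for cyclic groups $A$ of prime-power order in \cite{HT}. For any cyclic $A$, E.~I.~Khukhro \cite{khu25} obtained a bound for the Fitting height that depends also on $|C_G(A)|$.

The third line, in which only the rank of $C_G(A)$ is restricted, is due to E.~I.~Khukhro and V.~D.~Mazurov \cite{KM1,KM2}. They treated groups $A$ of prime order, and soluble groups $A$ of coprime order with $m$ exponential in $\alpha$. To our knowledge, no version of Theorem~A has been published for non-coprime actions of general nilpotent groups, even with the order of $C_G(A)$ in place of its rank.

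If $G$ is not soluble, then simple groups of Lie type over large fields can occur, much as in \cite{agks2}. The next theorem shows that there are few of them and that their Lie ranks are small.

\begin{theoremb}
There is an absolute constant $c'$ with the following property. Let a finite group $A\ne 1$ act on a finite group $G$, and put $\alpha=\alpha(A)$. Suppose that $A$ is nilpotent or $(|A|,|G|)=1$, and that $C_G(A)$ has rank at most $r$. Then
\begin{enumerate}
\item[\rm (a)] $G$ has a characteristic subgroup of $(|A|,r)$-bounded index whose generalized Fitting height is at most $c'\alpha\log 2\alpha$;
\item[\rm (b)] the number of non-abelian composition factors of $G$ is $(|A|,r)$-bounded;
\item[\rm (c)] each of these factors has $(|A|,r)$-bounded order or is a group of Lie type of $(|A|,r)$-bounded Lie rank.
\end{enumerate}
\end{theoremb}

There is also a consequence for infinite groups. It applies, for example, when the centralizer is a Chernikov group.

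\begin{corollaryc}
Let a finite nilpotent group $A\ne 1$ act on a periodic locally soluble group $G$, and put $\alpha=\alpha(A)$. If $C_G(A)$ has finite rank, then a normal subgroup of finite index in $G$ has a normal series of length at most $c\,\alpha\log 2\alpha$ with locally nilpotent factors.
\end{corollaryc}

These results are derived from the following theorem, in which nothing is assumed about the group $A$ or its centralizer.

\begin{theoremd}
There is an absolute constant $c''$ with the following property. Let $G$ be a soluble normal subgroup of a finite group $\Gamma$, let $1\ne A\leq\Gamma$, and put $\alpha=\alpha(A)$. If $h(G)>c''\alpha\log 2\alpha$, then $G$ contains a chief factor $U$ of $\Gamma$, of characteristic $p$ say, such that $[U,G]\ne 1$ and
$$
\dim C_U(B)\geq \frac{\dim U}{2^{10}|A|^3}\qquad\text{for every $p'$-subgroup $B\leq A$.}
$$
\end{theoremd}

The use of modules in which the fixed points occupy a definite proportion of the dimension comes from Hartley and Isaacs \cite[Theorem~B]{HI}, whose result requires coprime action. Following stabilizers of weights along the Fitting series is also a classical idea; see \cite{dade,tur}. What is different here is that we average. With a transitive $\Gamma$-set we associate the mean value of $2^{\alpha(A_\omega)}$ over its points $\omega$. We show that if there is no factor $U$ as in Theorem~D, then this mean can be increased by a constant factor by moving $O(\log 2\alpha)$ steps up the lower Fitting series. Since it never exceeds $2^\alpha$, the series is short. The argument needs neither $A$-invariant Sylow subgroups nor theorems of Hall--Higman type.

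Only Theorem~B depends on the classification of finite simple groups. As in \cite{agks2}, we use E.~P.~Vdovin's description of Carter subgroups of almost simple groups.

\section{Preliminaries}

Groups are finite except in Corollary~C, and simple groups are non-abelian. If $H$ acts on a set containing an object $x$, then $H_x$ is the stabilizer of $x$. In particular, for a subspace $X$ the subgroup $H_X$ is its setwise stabilizer, while $C_H(X)$ is its pointwise stabilizer.

\subsection*{Carter subgroups}
A Carter subgroup is a self-normalizing nilpotent subgroup. Every soluble group has one \cite{car}. The following fact is part of Vdovin's classification; it is read off from that classification in the proof of \cite[Corollary~4.3]{agks2}.

\begin{theorem}[{\cite{vdo}}]\label{t-vdo}
If $S$ is a simple group and $K$ is a Carter subgroup of a group lying between $S$ and $\Aut S$, then $|K\cap S|$ is divisible by $2$ or $3$.
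\end{theorem}

We deduce a refinement of the theorem of Belyaev and Hartley \cite{BH} that a nilpotent group cannot act fixed-point-freely on a simple group.

\begin{lemma}\label{l-simple}
If $S$ is a simple group and $A\leq\Aut S$ is nilpotent, then $|C_S(A)|$ is not coprime to $6|A|$.
\end{lemma}

\begin{proof}
Suppose the contrary. Then $Z(A)\cap S=1$, whence $A\cap S=1$ and $N_{SA}(A)=A\times C_S(A)$. The group $C_S(A)$ has odd order, so it is soluble and has a Carter subgroup~$K$. The normalizer of the nilpotent group $A\times K$ in $SA$ normalizes its Hall subgroup $A$, and therefore equals $A\times K$. This contradicts Theorem~\ref{t-vdo}.
\end{proof}

\subsection*{Rank}
We use two well-known results.

\begin{lemma}\label{l-rank}
{\rm (a) \cite{kov,gur,luc}} If all Sylow subgroups of a group have rank at most $r$, then the group has rank at most $r+1$.

{\rm (b)} A nilpotent group of automorphisms of an abelian $p$-group of rank $r$ has $r$-bounded rank.
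\end{lemma}

For soluble groups part (a) does not require the classification. For $p$-groups of automorphisms part (b) is the lemma of Gorchakov, Merzlyakov, and P.~Hall \cite{ros}. A $q$-group of automorphisms with $q\ne p$ embeds in $GL_r(p)$, so its abelian subgroups have rank at most $r$, and one applies that lemma to a maximal abelian normal subgroup.

\subsection*{Automorphisms}
If a $p'$-group $B$ acts on $G$ and $N$ is a $B$-invariant normal $p$-subgroup, then $C_{G/N}(B)=C_G(B)N/N$. We use this without further mention. If $A$ is nilpotent or is a $p'$-group, we write $A=A_p\times A_{p'}$, where $A_p$ is its Sylow $p$-subgroup.

\begin{lemma}\label{l-pp}
If a $p$-group $A$ acts on a $p$-group $Q$ and $C_Q(A)$ has rank at most $r$, then $Q$ has $(|A|,r)$-bounded rank.
\end{lemma}

\begin{proof}
Let $M$ be a maximal abelian normal subgroup of $Q\rtimes A$. The socle of the $\F_pA$-module $\Omega_1(M\cap Q)$ has dimension at most $r$, so this module embeds in $(\F_pA)^r$. Hence $M$ has bounded rank. As $M$ is self-centralizing, Lemma~\ref{l-rank}(b) completes the proof.
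\end{proof}

\begin{lemma}\label{l-quot}
Let $A$ act on $G$, where $A$ is nilpotent or $(|A|,|G|)=1$, and let $C_G(A)$ have rank at most $r$. If $N$ is a soluble $A$-invariant normal subgroup, then $C_{G/N}(A)$ has $(|A|,r,h(N))$-bounded rank.
\end{lemma}

\begin{proof}
By induction on $h(N)$ we may assume that $N$ is nilpotent. Factoring out a Sylow subgroup of $N$ of order coprime to $|A|$ does not increase the rank of the centralizer, and $N$ has at most $\alpha(A)$ other Sylow subgroups. So let $N\ne 1$ be a $p$-group. Replacing $G$, $N$, $A$ by $C_G(A_{p'})$, $C_N(A_{p'})$, $A_p$, we may assume that $A$ is a $p$-group.

Let $H/N=C_{G/N}(A)$. The group $H$ has an $A$-invariant Sylow $p$-subgroup, which has bounded rank by Lemma~\ref{l-pp}; in particular, so does $N$. Let $Q$ be a Sylow $q$-subgroup of $H$ for $q\ne p$, and put $Q_0=C_Q(N)$. Then $Q/Q_0$ acts faithfully on $N/\Phi(N)$ and so has bounded rank. Since $[H,A]\leq N$, the subgroup $N\times Q_0$ is $A$-invariant, and hence so is $Q_0$. Thus $[Q_0,A]\leq Q_0\cap N=1$, and $Q_0$ has rank at most $r$. Now apply Lemma~\ref{l-rank}(a) to $H$.
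\end{proof}

\subsection*{Linear groups}
The first lemma converts proportions of fixed vectors into dimensions.

\begin{lemma}\label{l-span}
Suppose that a vector space $W\ne 0$ is spanned by an orbit $O$ of a finite linear group. Then $|O\cap C|/|O|\leq \dim C/\dim W$ for every subspace $C$.
\end{lemma}

\begin{proof}
Choose a basis inside $O$. Every translate of it has at most $\dim C$ vectors in $C$, while the average number of such vectors is $\dim W\cdot |O\cap C|/|O|$.
\end{proof}

There is an absolute constant $c_0$ such that a soluble linear or permutation group of degree $d$ has derived length, and hence Fitting height, at most $c_0\log 2d$ \cite{new}.

\begin{lemma}\label{l-size}
There is an absolute constant $c_1\geq 1$ with the following property. Let $K$ be a soluble irreducible group of linear transformations of an $\F_p$-space $V$, let $s$ be a prime dividing $p|K|$, and let $D\geq 5$. If $h(K)\geq c_1\log D$, then $|V|\geq s^D$.
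\end{lemma}

\begin{proof}
Let $d=\dim V$. If $c_1$ is large enough, then $d\geq D^2$. This suffices when $s=p$, and also when $s\leq d+1$, because $(d+1)^{\sqrt d}\leq 2^d$ for $d\geq 25$.

Let $s\ne p$ and $s>d+1$. By the Fong--Swan theorem, $K$ has a faithful complex representation of degree at most $d$. By It\^o's theorem \cite[Theorem~14.6]{isa}, its Sylow $s$-subgroup is normal; let $Z$ be the centre of this subgroup. Suppose that $V$ has $m$ homogeneous components with respect to $Z$. Each of them is a space of dimension $e$, say, over the field generated by the image of $Z$, and this field has more than $s$ elements. So $|V|\geq s^{me}$. The kernel of the action of $K$ on the set of components acts semilinearly on each of them. Hence $h(K)\leq c_0\log 2m+1+c_0\log 2e$, and $me\geq D$ if $c_1$ is large enough.
\end{proof}

\section{Fixed points in chief factors}\label{s-chief}

In this section we prove Theorem~D. Throughout, $G$ is a soluble normal subgroup of~$\Gamma$, and $A\ne 1$ is a subgroup of $\Gamma$ of order $n$ with $\alpha(A)=\alpha$.

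\begin{definition*}
An abelian chief factor $U$ of $\Gamma$ of characteristic $p$ is \emph{rich} if $\dim C_U(B)\geq \dim U/(2^{10}n^3)$ for every $p'$-subgroup $B\leq A$.
\end{definition*}

We put
$$
\delta=2^{-\alpha-10},\qquad D=10^5\alpha^2,\qquad k=\lceil c_1\log D\rceil,\qquad f(\alpha)=70\alpha(k+1).
$$
Then $k\geq 2$ and $f(\alpha)=O(\alpha\log 2\alpha)$, and Theorem~D takes the following form.

\begin{theorem}\label{t-core}
If $G$ centralizes every rich chief factor of $\Gamma$ contained in $G$, then $h(G)\leq f(\alpha)$.
\end{theorem}

Let $h=h(G)$, and let $G=R_h>\dots>R_1>R_0=1$ be the lower Fitting series, so that $R_{i-1}$ is the nilpotent residual of $R_i$. Put $L_i=R_i/R_{i-1}$. For a prime $p$ let
$$
Y_{i,p}=\operatorname{Hom}(R_i,\F_p)=\operatorname{Hom}(L_i,\F_p).
$$
This is an $\F_p\Gamma$-module on which $R_i$ acts trivially. A \emph{space of level $i$} is a non-zero subspace of some $Y_{i,p}$. If $i<h$, then $[R_i,R_{i+1}]=R_i$, so the nilpotent group $L_{i+1}$ fixes no non-zero vector of $Y_{i,p}$. A $p$-group has non-zero fixed vectors in any non-zero module of characteristic $p$, and therefore
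\begin{equation}\label{e-fpf}
C_{Y_{i,p}}(O_{p'}(L_{i+1}))=0\qquad\text{for } 1\leq i<h.
\end{equation}

For $B\leq A$ put $w(B)=2^{\alpha(B)}$. Thus $1\leq w(B)\leq 2^\alpha\leq n$, and $w(B)\leq w(B_1)/2$ if $B<B_1$. For a transitive $\Gamma$-set $\Omega$ let
$$
w(\Omega)=\frac1{|\Omega|}\sum_{\omega\in\Omega}w(A_\omega).
$$
For $1\leq i\leq h$, let $\varphi_i$ be the maximum of $w(\Omega)$ over the transitive $\Gamma$-sets on which $R_i$ acts nontrivially. Clearly,
$$
1\leq\varphi_1\leq\varphi_2\leq\dots\leq\varphi_h\leq 2^\alpha .
$$
Our aim is the inequality $\varphi_i\leq 0.99\,\varphi_{i+k+1}$. We use the language of probability, with $\Ex$ denoting expectation; all distributions have finite support.

\subsection*{The space of an irreducible module}
Let $P=O_{p'}(L_j)$, and let $\mu$ be the isomorphism type of a nontrivial irreducible $\Fb P$-module. We attach to $\mu$ a space $X(\mu)$ of level $j$. Put $\bar P=P/\ker\mu$. The group $Z=Z(\bar P)$ is cyclic and acts by scalars.

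If $\bar P$ is abelian, let $q$ be the least prime dividing $|\bar P|$, and let $X(\mu)=\operatorname{Hom}(\bar P,\F_q)$, regarded as a subspace of $Y_{j,q}$.

Otherwise let $q$ be the least prime dividing $|Z_2(\bar P)/Z|$, and let $T/Z$ be the largest subgroup of exponent $q$ in $Z_2(\bar P)/Z$. For $u\in T$ the map $x\mapsto[u,x]$ is a homomorphism from $\bar P$ to the subgroup of order $q$ in $Z$. Identifying this subgroup with $\F_q$, we obtain an embedding of $T/Z$ in $Y_{j,q}$. Its image does not depend on the identification, and we denote it by $X(\mu)$.

In both cases $X(\mu^\gamma)=X(\mu)^\gamma$ for all $\gamma\in\Gamma$. For an $\Fb P$-module $W$ we write $W_\mu$ for its homogeneous component of type $\mu$. A \emph{random type of $W$} is a type $\mu$ chosen with probability $\dim W_\mu/\dim W$.

\begin{lemma}\label{l-type}
Let $S\leq\Gamma/R_{j-1}$, and let $W\ne 0$ be a finite-dimensional $\Fb[PS]$-module with $C_W(P)=0$.
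\begin{enumerate}
\item[\rm (a)] If $\dim C_W(S)\geq t\dim W$ and $\mu$ is a random type of $W$, then with probability at least $4t-3$ the group $S$ fixes $\mu$ and centralizes $X(\mu)$.
\item[\rm (b)] If $W=W_\mu$ has Brauer character $\chi$, then $|\chi(g)|\leq\chi(1)\,|[X(\mu),g]|^{-1/2}$ for every $p'$-element $g\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $W=W_\mu$ and $g\in S$; we work in $GL(W)$. Then $g$ centralizes $Z$. If $\bar P$ is abelian, then $g$ centralizes $X(\mu)$ and (b) is trivial.

Otherwise $X(\mu)\cong T/Z$ as $\langle g\rangle$-modules. Every $x\in T\setminus Z$ is conjugate in $\bar P$ to $\zeta x$ for some scalar $\zeta\ne 1$. Hence
\begin{equation}\label{e-T}
\chi(x)=0\quad\text{and}\quad\dim[W,x]\geq\tfrac12\dim W\qquad\text{for }x\in T\setminus Z .
\end{equation}
Let $m=|[X(\mu),g]|$, and choose $u_1,\dots,u_m\in T$ such that the commutators $[g,u_i]$ lie in different cosets of $Z$. If $g$ is a $p'$-element, then $\chi$ is afforded on the $p'$-group $T\langle g\rangle$ by a complex unitary representation. By \eqref{e-T}, the matrices of the elements $g^{u_i}=g[g,u_i]$ are pairwise orthogonal with respect to the Hermitian trace form. Each has squared norm $\chi(1)$ and trace $\chi(g)$. Bessel's inequality for the identity matrix gives $m|\chi(g)|^2/\chi(1)\leq\chi(1)$, which proves~(b).

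Still assuming $W=W_\mu$, suppose that an element $g\in S$ of any order does not centralize $X(\mu)$. Then $x=[g,u]\in T\setminus Z$ for some $u\in T$. As $\dim[W,x]\leq 2\dim[W,g]$, we obtain $\dim C_W(g)\leq\frac34\dim W$ from \eqref{e-T}.

For (a), write $W$ as the direct sum of the sums of $S$-orbits of homogeneous components. Call such a summand bad unless it is a single component $W_\mu$ with $S$ centralizing $X(\mu)$. In a bad summand the fixed space of $S$ has at most $3/4$ of the dimension: this was just shown for a single component, and for a longer orbit the proportion is at most $1/2$. If the bad summands have total dimension $b\dim W$, then $t\leq 1-b/4$, that is, $1-b\geq 4t-3$.
\end{proof}

\subsection*{The subgroup of a space}
Let $X\leq Y_{i,p}$ be a space of level $i$, where $i+k\leq h$. We call $X$ \emph{stable} if it is $R_{i+k}$-invariant; this property is shared by all $\Gamma$-conjugates of $X$. Let $s=s(X)$ be the largest prime dividing $p\,|A_X:C_A(X)|$, and define
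$$
S(X)=\begin{cases}
\big\langle a\in A_X \;\big|\; |[X,a]|\leq s^{24\alpha}\big\rangle&\text{if $X$ is stable},\\
A_X&\text{otherwise}.
\end{cases}
$$
In both cases $C_A(X)\leq S(X)\leq A_X$, and
\begin{equation}\label{e-S}
|A_X:C_A(X)|\leq s^\alpha,\qquad |[X,a]|>s^{24\alpha}\quad\text{for all }a\in A_X\setminus S(X).
\end{equation}
The second inequality will make the elements outside $S(X)$ negligible. On the other hand, $S(X)$ is on average hardly larger than a point stabilizer in some action at a slightly higher level.

\begin{lemma}\label{l-S}
If $X$ is a random space of level $i\leq h-k$ whose distribution is $\Gamma$-invariant, then $\Ex w(S(X))\leq 1.001\,\varphi_{i+k}$.
\end{lemma}

\begin{proof}
We may assume that $X$ is uniformly distributed on one $\Gamma$-orbit of subspaces of $Y_{i,p}$. If these are not stable, then $R_{i+k}$ acts nontrivially on this orbit, and $\Ex w(A_X)\leq\varphi_{i+k}$ by definition.

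Let $X$ be stable, and put $s=s(X)$. We claim that $|X|\geq s^D$. If $s\ne p$, choose $a\in A_X$ inducing an element of order $s$ on $X$, and a composition factor $V$ of $X$ for the soluble group $R_{i+k}\langle a\rangle$ on which $a$ acts nontrivially. If $s=p$, take $a=1$ and any composition factor $V$. By \eqref{e-fpf}, $R_{i+1}$ acts nontrivially on $V$, so the image of $R_{i+k}$ in $GL(V)$ has Fitting height $k$. The claim follows from Lemma~\ref{l-size}.

The group $S(X)$ is generated by at most $\alpha$ of its defining generators. Hence $|X:C_X(S(X))|\leq s^{24\alpha^2}$, and
$$
\dim C_X(S(X))\geq(1-24\alpha^2/D)\dim X=0.99976\dim X .
$$
Let $\mu$ be a random type of $X\otimes\Fb$ with respect to $O_{p'}(L_{i+1})$, and let $\lambda$ be a uniformly random non-zero vector of $X(\mu)$. By \eqref{e-fpf} and Lemma~\ref{l-type}(a), for any given $X$ we have $S(X)\leq A_\lambda$ with probability at least $0.99904$. The construction of $\lambda$ from $X$ does not involve $A$, and the distribution of $\lambda$ is $\Gamma$-invariant. Moreover, $R_{i+2}$ does not fix $\lambda$, by \eqref{e-fpf}. Therefore
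$0.99904\,\Ex w(S(X))\leq\Ex w(A_\lambda)\leq\varphi_{i+2}\leq\varphi_{i+k}$.
\end{proof}

\subsection*{The space of an orbit}
Let $\Omega$ be a transitive $\Gamma$-set on which $R_{j-1}$ acts trivially and $R_j$ does not. Let $O$ be an $R_j$-orbit in $\Omega$, and $q$ the least prime dividing $|O|$. We denote by $X(O)$ the set of all $\lambda\in Y_{j,q}$ that vanish on the stabilizer in $R_j$ of some, and hence every, point of $O$. Since $L_j$ is nilpotent, $X(O)\ne 0$. Thus $X(O)$ is a space of level $j$, and $X(O^\gamma)=X(O)^\gamma$ for $\gamma\in\Gamma$.

\begin{lemma}\label{l-orbit}
Suppose that $j+k\leq h$. Put $S=S(X(O))$, and let $t$ be the proportion of the points of $O$ that are fixed by $S$. Then
\begin{enumerate}
\item[\rm (a)] the average of $w(A_\omega)$ over $\omega\in O$ is at most $2^{-10}+\frac{1+t}2\,w(S)$;
\item[\rm (b)] either $t\leq 1/2$ or $S=C_A(X(O))$.
\end{enumerate}
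\end{lemma}

\begin{proof}
Write $X=X(O)$ and $s=s(X)$. Let $N\leq R_j$ be the common kernel of the elements of $X$, and $\bar O$ the set of $N$-orbits in $O$. These orbits have equal size. The group $R_j/N$, which is the dual space $X^*$, acts regularly on $\bar O$. So $\bar O$ is an affine space, on which $A_O\leq A_X$ acts by affine maps, with linear parts given by the action on $X^*$. Hence an element $a\in A_O$ fixes at most $|\bar O|/|[X,a]|$ points of $\bar O$. This gives (b), since $S\leq A_O$ when $t>0$.

The order of the image of $A_O$ in the affine group is divisible only by $q$ and by primes dividing $|A_X:C_A(X)|$, so it is at most $s^\alpha$. If $A_\omega\not\leq S$ for some $\omega\in O$, then the image of $\omega$ in $\bar O$ is fixed by an element of $A_O\setminus S$. By \eqref{e-S}, the proportion of such points $\omega$ is at most $s^{\alpha}s^{-24\alpha}\leq\delta$. They contribute at most $2^\alpha\delta=2^{-10}$ to the average. At every other point either $A_\omega=S$ or $w(A_\omega)\leq w(S)/2$, and (a) follows.
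\end{proof}

\subsection*{Growth of stabilizers}
The hypothesis of Theorem~\ref{t-core} is used only in the next lemma.

\begin{lemma}\label{l-gain}
Assume the hypothesis of Theorem~\ref{t-core}. If $0\ne v\in Y_{j,p}$ and $j+k+1\leq h$, then the orbit $v^\Gamma$ satisfies $w(v^\Gamma)\leq 0.953\,\varphi_{j+k+1}$.
\end{lemma}

\begin{proof}
Write $\varphi=\varphi_{j+k+1}$. Let $U$ be an irreducible quotient of the $\Fb\Gamma$-submodule of $Y_{j,p}\otimes\Fb$ generated by $v$, and let $\Omega$ be the orbit of the image of $v$ in $U$. Then $w(v^\Gamma)\leq w(\Omega)$. The groups $R_j$ and $O_p(L_{j+1})$ act trivially on $U$, so $R_{j+1}$ acts through $P=O_{p'}(L_{j+1})$. By \eqref{e-fpf}, $C_U(P)=0$.

The module $U$ is one of the Galois conjugate constituents of $U_0^*\otimes\Fb$, where $U_0$ is a chief factor of $\Gamma$ contained in $G$ and not centralized by $G$. By hypothesis $U_0$ is not rich. For a $p'$-group, the dimension of the fixed space is unchanged by duality and by Galois conjugation. So there is a $p'$-subgroup $B\leq A$ with
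\begin{equation}\label{e-poor}
\dim C_U(B)<\dim U/(2^{10}n^3).
\end{equation}

Choose an $R_{j+1}$-orbit $O\subseteq\Omega$ uniformly, and let $W$ be its span. Given $O$, choose independently a uniformly random $u\in O$ and a random type $\mu$ of the $P$-module $W$. Let $u_\mu$ be the component of $u$ in $U_\mu$. It is non-zero, because $u$ generates $W$ under $P$. The joint distribution of $(O,u,\mu)$ is $\Gamma$-invariant. Put
$$
S=S(X(O)),\qquad S'=S(X(\mu)).
$$
Both spaces have level $j+1$, so Lemma~\ref{l-S} gives
\begin{equation}\label{e-both}
\Ex w(S)\leq 1.001\,\varphi,\qquad \Ex w(S')\leq 1.001\,\varphi .
\end{equation}

\smallskip
\noindent\textbf{Step 1.} \emph{The probability that $S'$ fixes $u_\mu$ is at most $2\delta$.}

Fix $\mu$. For $H\leq B_\mu$ put $\rho(H)=\dim C_{U_\mu}(H)/\dim U_\mu$, and let $B_0=B_\mu\cap S'$. By Clifford's theorem, $\Gamma_\mu$ is irreducible on $U_\mu$. The conditional distribution of $u_\mu$ is $\Gamma_\mu$-invariant, so by Lemma~\ref{l-span} the conditional probability that $S'$ fixes $u_\mu$ is at most $\rho(B_0)$.

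Let $\chi$ be the Brauer character of $U_\mu$, and $s=s(X(\mu))$. By \eqref{e-S} we have $|B_\mu:B_0|\leq s^\alpha$. By \eqref{e-S} and Lemma~\ref{l-type}(b), $|\chi(a)|\leq s^{-12\alpha}\chi(1)$ for $a\in B_\mu\setminus B_0$. Hence
$$
\rho(B_0)=|B_\mu:B_0|\,\rho(B_\mu)-\frac1{|B_0|}\sum_{a\in B_\mu\setminus B_0}\frac{\chi(a)}{\chi(1)}
\leq n\rho(B_\mu)+s^{-11\alpha}\leq n\rho(B_\mu)+\delta .
$$
Now let $\mu$ vary. It is uniformly distributed on the types occurring in $U$, since $\Gamma$ permutes them transitively. Also,
$$
\dim C_U(B)=\sum_\mu\frac{\dim C_{U_\mu}(B_\mu)}{|B:B_\mu|}\geq\frac{\dim U}{n}\,\Ex\rho(B_\mu).
$$
By \eqref{e-poor}, $n\,\Ex\rho(B_\mu)<2^{-10}/n\leq\delta$. This completes Step~1.

\smallskip
\noindent\textbf{Step 2.} \emph{Let $\xi=1$ if $S$ fixes $u$, fixes $\mu$, and centralizes $X(\mu)$, and let $\xi=0$ otherwise. Then}
\begin{equation}\label{e-xi}
\Ex\big(\xi\,w(S)\big)\leq\tfrac12\,\Ex w(S')+2^{-9}.
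\end{equation}

Indeed, if $\xi=1$, then $S$ fixes $u_\mu$ and $S\leq C_A(X(\mu))\leq S'$. Unless $S'$ fixes $u_\mu$, it follows that $S<S'$ and $w(S)\leq w(S')/2$. By Step~1 the exceptional event contributes at most $2\delta\cdot 2^\alpha=2^{-9}$.

\smallskip
\noindent\textbf{Step 3.} \emph{Conclusion.}

Fix $O$, and let $t$ be the proportion of its points fixed by $S$. We claim that $\Ex(\xi\mid O)\geq t(4t-3)$. We may assume that $t>0$. Then $S$ stabilizes $O$ and $W$, and $\dim C_W(S)\geq t\dim W$ by Lemma~\ref{l-span}. The claim now follows from Lemma~\ref{l-type}(a) and the independence of $u$ and $\mu$.

The inequality $(1-t)^2\geq 0$ can be written as
$$
\frac{1+t}2\leq\frac9{10}+\frac1{10}\,t(4t-3).
$$
We substitute this in Lemma~\ref{l-orbit}(a) and average over $O$. Using \eqref{e-both}, \eqref{e-xi}, and $\varphi\geq 1$, we obtain
\begin{align*}
w(\Omega)&\leq 2^{-10}+0.9\,\Ex w(S)+0.1\,\Ex\big(\xi\,w(S)\big)\\
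&\leq 0.0012+0.95\cdot 1.001\,\varphi\leq 0.953\,\varphi .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-core}]
Let $1\leq i\leq h-k-1$ and $\varphi=\varphi_{i+k+1}$. Take a transitive $\Gamma$-set $\Omega$ with $w(\Omega)=\varphi_i$ on which $R_i$ acts nontrivially, and let $j\leq i$ be least such that $R_j$ acts nontrivially. Let $O$ be a uniformly random $R_j$-orbit in $\Omega$, and $X=X(O)$. The two parts of Lemma~\ref{l-orbit} together give
$$
\varphi_i\leq 2^{-10}+\tfrac34\,\Ex w(S(X))+\tfrac14\,\Ex w(C_A(X)).
$$
If $v$ is a non-zero vector in one of the spaces $X(O)$, then $\Ex w(C_A(X))\leq w(v^\Gamma)$. By Lemmas~\ref{l-S} and~\ref{l-gain},
$$
\varphi_i\leq 2^{-10}+\big(\tfrac34\cdot 1.001+\tfrac14\cdot 0.953\big)\varphi\leq 0.99\,\varphi_{i+k+1}.
$$
If $h>f(\alpha)=70\alpha(k+1)$, we can apply this inequality $70\alpha$ times. Since $0.99^{70}<1/2$, we obtain $1\leq\varphi_1\leq 0.99^{70\alpha}\,2^\alpha<1$, a contradiction.
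\end{proof}

\section{The soluble case}

We now prove Theorem~A in the following form.

\begin{theorem}\label{t-sol}
Let a group $A\ne 1$ act on a soluble group $G$, where $A$ is nilpotent or $(|A|,|G|)=1$. Suppose that $C_G(A)$ has rank at most $r$, and put $f=f(\alpha(A))$. Then $|G:F_{2f+1}(G)|$ is $(|A|,r)$-bounded.
\end{theorem}

\begin{proof}
Here ``bounded'' means ``$(|A|,r)$-bounded''. The order of a soluble group is bounded in terms of the order of its Fitting subgroup. So it suffices to bound $|F_{2f+2}(G):F_{2f+1}(G)|$, and we may assume that $G=F_{2f+2}(G)$. Put $\Gamma=G\rtimes A$.

By Lemma~\ref{l-quot}, the centralizer of $A$ in each $G/F_i(G)$ has bounded rank. Let $Q_{i,p}$ be the Sylow $p$-subgroup of $F_{i+1}(G)/F_i(G)$, for $p$ dividing $|G|$. By Lemma~\ref{l-pp} applied to the action of $A_p$, the ranks of all the groups $C_{Q_{i,p}}(A_{p'})$ are at most some bounded number~$r_1$.

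Refine the Fitting series of $G$ to a $\Gamma$-chief series. Every chief factor of $\Gamma$ contained in $G$ is $\Gamma$-isomorphic to a factor of this series. If $U$ is a factor within $Q_{i,p}$, then $C_U(A_{p'})$ is a section of $C_{Q_{i,p}}(A_{p'})$. Hence every rich factor has dimension at most $d=2^{10}|A|^3r_1$.

By Clifford's theorem $G$ acts completely reducibly on each rich factor $U$. By Mal'cev's theorem on soluble linear groups \cite[Theorem~3.6]{weh}, $G/C_G(U)$ therefore has an abelian normal subgroup of $d$-bounded index. So there is a bounded number $e$ such that the derived subgroup $N$ of $G^e=\langle g^e\mid g\in G\rangle$ centralizes all rich factors in $G$. Theorem~\ref{t-core} applied to $N$ gives $h(N)\leq f$. Thus $G^e\leq F_{f+1}(G)$, and $\bar G=G/F_{f+1}(G)$ has exponent dividing $e$.

It follows that only boundedly many of the groups $Q_{i,p}$ with $i\geq f+1$ are nontrivial. For each of them $C_{Q_{i,p}}(A_{p'})$ has bounded rank and exponent, and hence bounded order. A rich factor $U$ within $Q_{i,p}$ contributes $|C_U(A_{p'})|>1$ to this order. So our chief series has boundedly many rich factors in $\bar G$, each of order at most $e^d$. The intersection $\bar N$ of their centralizers has bounded index in $\bar G$. By Theorem~\ref{t-core} applied to the normal subgroup $\bar N$ of $\bar G\rtimes A$, we have $\bar N\leq F_f(\bar G)=F_{2f+1}(G)/F_{f+1}(G)$. The result follows.
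\end{proof}

\begin{proof}[Proof of Corollary~C]
The group $G$ is the directed union of its finite $A$-invariant subgroups $H$, which are soluble. By Theorem~\ref{t-sol} there is a number $b$ such that each $H$ has a chain of normal subgroups $1=H_0\leq H_1\leq\dots\leq H_{2f+1}$ with nilpotent factors and $|H:H_{2f+1}|\leq b$. Under intersection with smaller subgroups, the finite non-empty sets of such chains form an inverse system. Take an element of its limit and let $G_i$ be the union of the corresponding subgroups $H_i$. Then the $G_i$ are normal in $G$, the factors $G_{i+1}/G_i$ are locally nilpotent, and $|G:G_{2f+1}|\leq b$.
\end{proof}

\section{The general case}

Recall that the generalized Fitting height of a group is the length of the series obtained by repeatedly taking the generalized Fitting subgroup. It does not exceed the length of any normal series whose factors are nilpotent or are direct products of simple groups.

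We use three standard consequences of the classification; see \cite[Chapters~2, 4, 5]{gls} and, for classical groups, \cite[Chapter~3]{BG}. Let $S$ be a simple group.
\begin{enumerate}
\item[(i)] The group $\Aut S/S$ is soluble of derived length at most $3$.
\item[(ii)] Every subgroup of $\Aut S$ of order coprime to $|S|$ is cyclic.
\item[(iii)] Let $q$ be a prime and $m$ a positive integer. If $S$ is alternating or classical, of degree or dimension large enough in terms of $q$ and $m$, then $C_S(z)$ has a section isomorphic to $\operatorname{Alt}(m)$ for every $z\in\Aut S$ of order $q$.
\end{enumerate}

\begin{proof}[Proof of Theorem~B]
Again ``bounded'' means ``$(|A|,r)$-bounded'', and $f=f(\alpha)$. Let $R$ be the soluble radical of $G$, and $F=F_{2f+1}(R)$. By Theorem~\ref{t-sol}, $|R:F|$ is bounded, and hence so is $h(R)$. By Lemma~\ref{l-quot}, the rank of $C_{G/R}(A)$ is at most some bounded number $r_2$.

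Write the socle of $G/R$ as $M=M_1\times\dots\times M_t$, where each $M_i$ is the product of one $A$-orbit of simple factors. Let $S_i$ be a simple factor of $M_i$, and $A_i$ the image of $N_A(S_i)$ in $\Aut S_i$. Then $C_{M_i}(A)\cong C_{S_i}(A_i)$. The group $A_i$ is nilpotent, by (ii) in the coprime case. By Lemma~\ref{l-simple}, each $C_{M_i}(A)$ contains an element whose order is a prime dividing $6|A|$. Since $C_M(A)$ is the direct product of the $C_{M_i}(A)$, a given prime can occur for at most $r_2$ values of $i$. Hence $t\leq(\alpha+2)r_2$, and $M$ has at most $|A|(\alpha+2)r_2$ simple factors.

Let $K/R$ be the kernel of the action of $G/R$ on the set of these factors. Then $|G:K|$ is bounded. Since $M$ has trivial centralizer in $G/R$, the quotient of $K/R$ by $M$ is soluble of derived length at most $3$ by (i). This proves (b).

The subgroup $G_0=C_K(R/F)$ is characteristic and has bounded index in $G$. The image of $G_0\cap R$ in $R/F$ is abelian, so $h(G_0\cap R)\leq 2f+2$. The group $G_0/(G_0\cap R)$ is isomorphic to a normal subgroup of $K/R$, and so has generalized Fitting height at most~$4$. Thus $G_0$ has generalized Fitting height at most $2f+6$, which proves (a).

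For (c) it suffices to consider the groups $S_i$, since the other non-abelian composition factors occur in $G/K$. So we must show that a simple group $S$ with a nilpotent group of automorphisms $A$ such that $C_S(A)$ has rank at most $r$ has bounded order or bounded Lie rank. We use induction on $|A|$, and may assume that $S$ is alternating or classical. For these groups, bounding the degree or dimension is equivalent to bounding the degrees of alternating sections. In particular, the case $A=1$ is clear. Otherwise choose $z\in Z(A)$ of prime order. The group $A/\langle z\rangle$ acts on $C_S(z)$ with fixed-point subgroup $C_S(A)$. Either $A=\langle z\rangle$ and $C_S(z)$ has rank at most $r$, or (c) holds for $C_S(z)$ by induction. In both cases the alternating sections of $C_S(z)$ have bounded degree. By (iii), the degree or dimension of $S$ is bounded.
\end{proof}

\section{Examples}\label{s-ex}

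Known constructions show the limits of Theorems~A and~B.

\begin{example}
Let $A$ be any non-nilpotent group. S.~D.~Bell and B.~Hartley \cite{bell} constructed soluble groups $G$ of arbitrarily large Fitting height on which $A$ acts with $C_G(A)=1$. For such $A$ no term of the Fitting series has index bounded in terms of $|A|$ and $r$. Thus, without coprimeness, Theorem~A holds precisely for nilpotent groups $A$.
\end{example}

\begin{example}
For any soluble group $A$, F.~Gross \cite{gro} constructed a soluble group $H$ of Fitting height $\alpha(A)$ on which $A$ acts with $C_H(A)=1$. The diagonal action on a direct power $G=H^t$ is also fixed-point-free, and $|G:F_m(G)|\geq 2^t$ for $m<\alpha(A)$. So the number $m$ in Theorem~A must be at least $\alpha(A)$. The same device shows that Theorem~A gives $h(G)\leq c\,\alpha\log 2\alpha$ when $C_G(A)=1$. Our method does not decide whether the logarithmic factor in Theorem~A can be removed.
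\end{example}

\begin{example}
Let $G=PSL_2(p^e)$, where $p\geq 5$ is a prime, and let $A$ be generated by an involution of $G$. Then $C_G(A)$ is dihedral and has rank $2$, while $G$ is simple of rank at least $e$. Hence in Theorem~B the factors of Lie type cannot be excluded, and there is no bound for their Pr\"ufer ranks.
\end{example}

\end{document}
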